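# Reaching the complete basis set limit at polylogarithmic overhead through a Hermitian form of the transcorrelated method

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum algorithms for chemistry work in a finite basis, and their cost grows as a power of its size. The transcorrelated method reduces the basis that is needed. However, it gives up Hermiticity and the variational bound, and it leaves the power law in place. We show that the gradient of the Jastrow factor can be used to remove the power law altogether. It yields a Hermitian form of the molecular Hamiltonian with bounded coefficients, whose resolvent can be block encoded at a cost polylogarithmic in the basis size. Consider $n$ electrons, nuclei of bounded charge and separation bounded from below, and a localized trial state with ground-state overlap $\gamma$. We prove that the exact continuum ground-state energy can be estimated to within $\varepsilon$ using $\tilde O(n^2/(\gamma\varepsilon))$ gates and $\tilde O(n)$ qubits, apart from trial-state preparation. The bound includes all basis-set and finite-volume errors and assumes no spectral gap. The best earlier bounds known to us scale as $\varepsilon^{-4/3}$. The algorithm is intended for fault-tolerant hardware.

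## I. Introduction

Molecular energies are among the main targets of quantum computing. They can be compared with experiment only near the complete basis set (CBS) limit, so the cost of an algorithm should include the cost of reaching that limit. In this work, we prove that the CBS limit can be reached with only polylogarithmic overhead. Our starting point is the transcorrelated (TC) approach that Dobrautz *et al.* [1] brought to quantum hardware.

The obstacle is the Coulomb singularity. It produces cusps in the wavefunction [2], which smooth basis functions resolve slowly. Berry *et al.* [3] recently proved that $N$ plane waves give a ground-state energy error of $O(1/N)$, and they report a concurrent result of Fang and Zhang.

First quantization stores each electron in $O(\log N)$ qubits, but known gate counts remain polynomial in $N$. The interaction-picture algorithm [4] has the mildest dependence, $N^{1/3}/\varepsilon$, which becomes $\varepsilon^{-4/3}$ at the CBS limit. Spectral amplification [5] and the quantum fast multipole method [6] improve the dependence on the number of electrons, but not this exponent.

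Explicitly correlated methods treat the cusp directly. The TC method [7] absorbs a Jastrow factor into the Hamiltonian through a similarity transformation, and is expected to improve the basis-set error to $O(N^{-5/3})$ [8]. Ref. [1] obtained near-experimental results for H$_2$ and LiH with two and four qubits. The price was a non-Hermitian Hamiltonian with $O(N^6)$ terms, whose energies can fall below the exact one. Canonical transcorrelation [9] stays Hermitian by truncating a commutator series.

Later work [10, 11] applied non-Hermitian quantum eigenvalue estimation [12] to TC Hamiltonians. Its cost contains both the norm of the Hamiltonian and an eigenvector condition number. Hong *et al.* [13] analyzed the resulting trade-off and found a polynomial gain in a solvable model.

Our approach differs from these in three ways. **(a)** The Jastrow factor is used to make a large basis cheap, and the wavefunction is left untransformed. **(b)** The operator is Hermitian and variational up to an exponentially small term. It needs neither three-body integrals nor Jastrow optimization. **(c)** The error is proved against the Hamiltonian in free space, with explicit dependence on the number of electrons.

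Several ingredients are known. The pair function is Giner's [14]. Writing a singular potential as a divergence is a standard tool [15], as is factorizing the resolvent around the kinetic energy [16]. Quantum preconditioning by a fast-invertible term is due to Tong *et al.* [17], and preconditioned gradients have been block encoded for elliptic equations [18]. We also use the IMS and Agmon identities [19], the fast Gauss transform [20] with sorting networks in the manner of Ref. [6], and the energy search of Lin and Tong [21]. To our knowledge, the cutoff-independent encoding of the Coulomb problem, the energy cap that makes its normalization extensive, and the resulting cost bound are new.

## II. Theory and Algorithms

We write $x=(\mathbf r_1,\dots,\mathbf r_n)\in\mathbb R^d$ with $d=3n$. In atomic units, the Born–Oppenheimer Hamiltonian is $H=T+V$, where $T=-\frac12\nabla^2$ and

$$V=\sum_{i<j}\frac1{|\mathbf r_{ij}|}-\sum_{i,a}\frac{Z_a}{|\mathbf r_{ia}|}+V_{nn}.\tag{1}$$

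Here $\mathbf r_{ij}=\mathbf r_i-\mathbf r_j$, $\mathbf r_{ia}=\mathbf r_i-\mathbf R_a$, and $V_{nn}$ is the nuclear repulsion. Wavefunctions carry spin, on which all operators act trivially. We denote by $E_0\le E_1\le\dots$ the min–max values of $H$ on antisymmetric functions.

Throughout, we assume that there are at most $Zn$ nuclei, with integer charges $1\le Z_a\le Z$ and mutual distances at least $\rho$. Their coordinates have at most $b_0$ binary digits on either side of the point. Constants $c$, $C$ and $C_j$ depend only on $Z$ and $\rho$.

For a range $s>0$ and $r=|\mathbf r|$, define

$$\mathbf f_s=\frac{\operatorname{erfc}(r/s)}{2}\,\frac{\mathbf r}{r},\qquad v_s=\frac{\operatorname{erf}(r/s)}{r},\qquad w_s=\frac{e^{-r^2/s^2}}{\sqrt\pi\,s},$$

with $\mathbf f_s(0)=0$. Differentiation gives

$$1/r=\nabla\cdot\mathbf f_s+v_s+w_s.\tag{2}$$

This also holds as an identity of distributions, because $\mathbf f_s$ is bounded.

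The radial field $\mathbf f_s$ is the gradient of a pair function $u_s$. We take the Jastrow exponent $J=\sum_{i<j}u_\ell(\mathbf r_{ij})-2\sum_{i,a}Z_au_1(\mathbf r_{ia})$, with $\ell$ fixed below. Its gradient $F=\nabla J=F^{ee}+F^{en}$ has components

$$F_i^{ee}=\sum_{j\ne i}\mathbf f_\ell(\mathbf r_{ij}),\qquad F_i^{en}=-2\sum_aZ_a\mathbf f_1(\mathbf r_{ia}).$$

By Eq. (2), $V=\frac12\nabla\cdot F+W$ with the smooth function

$$W=\sum_{i<j}(v_\ell+w_\ell)(\mathbf r_{ij})-\sum_{i,a}Z_a(v_1+w_1)(\mathbf r_{ia})+V_{nn}.\tag{3}$$

The TC Hamiltonian is $\bar H=e^{-J}He^J=T+W-F\cdot\nabla-\frac12|F|^2$, and its three-body terms lie in $|F|^2$. They cancel in the elementary identity $H=\frac12(\bar H+\bar H^\dagger)+\frac12|F|^2$, which reads

$$\langle\psi|H|\psi\rangle=\tfrac12\|\nabla\psi\|^2-\operatorname{Re}\langle\nabla\psi|F\psi\rangle+\langle\psi|W|\psi\rangle.\tag{4}$$

This form is exact, Hermitian and free of singular coefficients. The singularity has been exchanged for one derivative, which the kinetic energy can absorb.

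The coefficients are still large when many electrons crowd together: $|F|^2$ can reach order $n^3$. We therefore cap the potential on such configurations. Let $b\ge b_0+\log_2n+2$ be an integer that sets the precision, and choose

$$\Lambda\simeq C_1(n+b^3),\quad \ell=\Lambda^{-1/3},\quad L=2^b,\quad D\simeq6\sqrt\Lambda\,L,\quad \mu=C_2\Lambda.\tag{5}$$

Here $\Lambda$ is rounded up to a power of 8 and $D$ to a power of 2. Let $\kappa(t)=3t^2-2t^3$ on $[0,1]$, continued by 0 to the left and by 1 to the right. Set

$$G=W+\frac{|x|^2}{L^2},\qquad \theta=\frac\pi2\,\kappa\!\left(\frac G\Lambda-4\right)^{b},\qquad \chi=\cos\theta,\qquad\sigma=\sin\theta.$$

The capped Hamiltonian is

$$\tilde H=T+\tilde V,\qquad \tilde V=\chi^2V+\sigma^2\Lambda.\tag{6}$$

Its potential equals $V$ where $G\le4\Lambda$ and equals $\Lambda$ where $G\ge5\Lambda$. The product rule gives $\tilde V=\frac12\nabla\cdot\tilde F+\tilde W$, with

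$$\tilde F=\chi^2F,\qquad \tilde W=\chi^2W+\sigma^2\Lambda+\chi\sigma\,\nabla\theta\cdot F.\tag{7}$$

In Sec. V A we prove that, for every configuration,

$$|\tilde F|\le C\sqrt\Lambda,\qquad|\tilde W|\le C\Lambda.\tag{8}$$

We also show there that $\chi$ vanishes outside a ball lying strictly inside the cube $[-D/2,D/2]^d$. We may thus regard $\tilde H$ as an operator on this cube with periodic boundary conditions, without any image interactions.

Let $\Pi$ project onto the plane waves with momentum components $2\pi j/D$, $-m/2\le j<m/2$, where

$$m=2^bD,\qquad N=m^3=2^{O(b)},\qquad K=\pi m/D=\pi2^b.\tag{9}$$

The finite-basis Hamiltonian is $H_N=\Pi\tilde H\Pi$. Its norm is exponential in $b$, so we work with its resolvent. Define

$$A=\begin{pmatrix}\sqrt\mu\\ \nabla/\sqrt2\end{pmatrix}(T+\mu)^{-1/2},\qquad M(x)=\begin{pmatrix}\tilde W/\mu&-\tilde F^{\mathsf T}/\sqrt{2\mu}\\-\tilde F/\sqrt{2\mu}&0\end{pmatrix}.\tag{10}$$

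The map $A$ is an isometry and is diagonal in momentum. We call its first component $A_0$. The $(d+1)\times(d+1)$ matrix $M$ is diagonal in position. By Eq. (8), we can fix $C_2\ge8$ so that $|\tilde W|/\mu\le\frac18$ and $|\tilde F|/\sqrt{2\mu}\le\frac18$. Then $\|M\|\le\frac14$.

Integration by parts, as in Eq. (4), gives

$$H_N+\mu=(T+\mu)^{1/2}(1+X)(T+\mu)^{1/2},\qquad X=\Pi A^\dagger MA\,\Pi.$$

Since $\|X\|\le\frac14$, it follows that

$$B:=\frac\mu2(H_N+\mu)^{-1}=A_0\Big[\sum_{k\ge0}2^{-k-1}(-2X)^k\Big]A_0,\qquad 0<B\le\tfrac23.\tag{11}$$

No normalization in Eq. (11) depends on the momentum cutoff. The costs are as follows, with $\tilde O$ hiding factors polynomial in $b$.

- Applying $A$ or $M$ takes $\tilde O(n)$ gates.
- Applying $B$ takes $O(b)$ uses of each.
- Resolving an energy to within $\varepsilon$ takes $\tilde O(\mu/\varepsilon)=\tilde O(n/\varepsilon)$ uses of $B$.

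## III. Results and Discussion

We count Clifford+$T$ gates with all-to-all connectivity and use no quantum random access memory. A unitary *block encodes* an operator if it reduces to that operator when its ancillas start in, and are projected onto, $|0\rangle$. The proofs are given in Sec. V.

### A. Ground-state energy at the CBS limit

**Theorem 1.** *Let $0<\varepsilon,\gamma\le1$ and $b\ge b_0+C_3\log_2(2n/(\gamma\varepsilon))$. Assume the following.*

1. *$E_0\le0$ is an eigenvalue of $H$, with normalized eigenfunction $\Psi_0$.*
2. *There is a normalized $\phi$, supported in $|x|\le2^{b_0}$, with $|\langle\phi|\Psi_0\rangle|\ge\gamma$.*
3. *A circuit $U_\phi$ prepares an antisymmetric state $\phi_N$ in the basis (9) with $\|\phi_N-\phi\|\le\gamma/4$.*

*Then $E_0$ can be estimated to within $\varepsilon$, with probability at least $2/3$, using $\tilde O(1/\gamma)$ calls to $U_\phi$ and its inverse and, in addition,*

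$$\tilde O\!\left(\frac{n^2}{\gamma\varepsilon}\right)\text{ gates},\qquad \tilde O\!\left(\frac{n}{\gamma\varepsilon}\right)\text{ depth},\qquad\tilde O(n)\text{ qubits}.$$

The energy $E_0$ is that of Eq. (1) on all of $\mathbb R^{3n}$. The condition $E_0\le0$ says only that the molecule lies no higher in energy than its separated electrons and nuclei. No gap or decay rate of $\Psi_0$ enters, and only the trial state has to be localized. Determinants of Gaussian orbitals can be prepared in this representation at a cost polylogarithmic in $N$ [22].

### B. Variational bound and cost of one step

Theorem 1 rests on two statements. The first compares $H_N$ with the continuum. We write $\mathrm{poly}(\Lambda)$ for $C\Lambda^C$. Let $0\le\zeta\le1$ be a smooth radial cutoff, obtained by dilating a fixed profile, that equals 1 for $|x|\le L/2$ and 0 for $|x|\ge L$.

**Theorem 2.** *(a) If $E_k\le0$, the $k$-th antisymmetric eigenvalue of $H_N$ is at least $E_k-\frac12\Lambda4^{-b}$.*

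*(b) If $H\Psi=E\Psi$ with $\|\Psi\|=1$ and $E\le0$, then $\|(H_N-E)\Pi\zeta\Psi\|\le\mathrm{poly}(\Lambda)\,2^{-b}$.*

Part (a) bounds the undershoot of the exact energy, which Ref. [1] could assess only numerically. Both parts also cover excited states. The second statement gives the circuit.

**Theorem 3.** *An operator within $2^{-b}$ of $B$ in norm can be block encoded with $n\,\mathrm{poly}(b)$ gates and qubits, in depth $\mathrm{poly}(b)$.*

### C. Comparison with earlier algorithms and hardware requirements

Table I lists the leading first-quantized algorithms. At fixed $n$, the $O(1/N)$ error bound [3] calls for $K^3\sim1/\varepsilon$. To display the dependence on $n$ as well, the last column models the basis-set error as extensive, so that $K^3\sim n/\varepsilon$. This model is used only for the earlier algorithms.

**Table I.** Gate counts at constant overlap and momentum cutoff $K$, omitting logarithms and $o(1)$ exponents. For Ref. [5], the reported normalization is multiplied by $\tilde O(n)$ gates per step.

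| Method | At cutoff $K$ | At total CBS error $\varepsilon$ |
|---|---|---|
| Interaction picture [4] | $n^3K/\varepsilon$ | $n^{10/3}\varepsilon^{-4/3}$ |
| Spectral amplification [5] | $(n^{5/2}K+n^2K^{3/2})/\varepsilon$ | $n^{17/6}\varepsilon^{-4/3}+n^{5/2}\varepsilon^{-3/2}$ |
| Fast multipole method [6] | $(n^{5/3}K+nK^2)/\varepsilon$ | $n^2\varepsilon^{-4/3}+n^{5/3}\varepsilon^{-5/3}$ |
| **This work** | $n^2/\varepsilon$ | $n^2\varepsilon^{-1}$ |

Our entry in the last column is below each of the others by at least $\varepsilon^{-1/3}$, for every $n$. Its $1/\varepsilon$ dependence is the Heisenberg scaling that phase estimation has in a fixed basis. On a fixed coarse grid, Ref. [6] retains the smaller exponent of $n$, but it then has an uncontrolled total error.

For the TC schemes, even an $N^{-5/3}$ rate requires $N\sim\varepsilon^{-3/5}$ orbitals. The encoding of Ref. [1] needs a comparable number of qubits, whereas our qubit count is polylogarithmic in $1/\varepsilon$. Refs. [10, 11, 13] pay for a Hamiltonian norm that grows with $N$ and for an eigenvector condition number. Neither factor appears in Theorem 1.

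These gains are asymptotic. We have not optimized the constants or the powers of $b$, and we report no simulations. The algorithm needs error correction and does not reduce the two- and four-qubit demonstrations of Ref. [1].

## IV. Conclusions and Outlook

The gradient of a cusp-satisfying Jastrow factor turns the Coulomb Hamiltonian into a Hermitian form with bounded coefficients. Combined with an energy cap, this gives a resolvent whose encoding has an extensive energy scale and a cost polylogarithmic in the basis size. Given a good trial state, CBS energies then cost $\tilde O(n^2/\varepsilon)$ gates, with all discretization errors proved.

We do not know whether the power $n^2$ is optimal. Constant-factor estimates, periodic solids and real-time dynamics are natural next steps.

## V. Methods

### A. Bounds on the transcorrelated coefficients

We write $q[\psi]=\langle\psi|H|\psi\rangle$ for the quadratic form on $H^1(\mathbb R^d)$.

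**Lemma 4.** *For any $\Lambda\ge\max(n,8)$ and $\ell=\Lambda^{-1/3}$, we have $W\ge-C_0n$ and*

$$q[\psi]\ge\tfrac14\|\nabla\psi\|^2+\langle\psi|\tfrac12W-C_0n|\psi\rangle.\tag{12}$$

*Wherever $W\le5\Lambda$, we have $|F|\le C\sqrt\Lambda$ and $|\nabla W|\le C\Lambda^{7/6}$.*

*Proof.* Let $z_\alpha$ and $\mathbf y_\alpha$ run over the charges and positions of all electrons and nuclei. Split $W=P+Q+S$, with

$$P=\sum_{i<j}p(\mathbf r_{ij}),\qquad p=v_\ell-v_1+w_\ell=\frac2{\sqrt\pi}\int_1^{1/\ell}e^{-t^2r^2}dt+w_\ell,$$

$$Q=\frac12\sum_{\alpha,\beta}z_\alpha z_\beta\,v_1(\mathbf y_\alpha-\mathbf y_\beta),$$

$$S=-\sum_\alpha\frac{z_\alpha^2}{\sqrt\pi}-\sum_{i,a}Z_aw_1(\mathbf r_{ia})+\sum_{a<a'}Z_aZ_{a'}\frac{\operatorname{erfc}|\mathbf R_a-\mathbf R_{a'}|}{|\mathbf R_a-\mathbf R_{a'}|}.$$

Because the nuclei are separated, sums of Gaussian tails over them are uniformly bounded. Hence $|S|\le Cn$ and $|\nabla S|+|F^{en}|\le C\sqrt n$.

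Next, $v_1(\mathbf r)=\int\hat v(\mathbf k)\,e^{i\mathbf k\cdot\mathbf r}d\mathbf k$ with $\hat v=e^{-k^2/4}/(2\pi^2k^2)\ge0$. With $\varrho=\sum_\alpha z_\alpha e^{i\mathbf k\cdot\mathbf y_\alpha}$, we have $Q=\frac12\int\hat v|\varrho|^2\ge0$. The Cauchy–Schwarz inequality gives $|\nabla_iQ|\le\int\hat v\,k|\varrho|\le C\sqrt Q$, so $|\nabla Q|\le C\sqrt{nQ}$. Since $P\ge0$, we obtain $W\ge-Cn$. We also obtain $P,Q\le C\Lambda$ wherever $W\le5\Lambda$.

As $\ell\le\frac12$, the integral form of $p$ gives $p\ge2w_\ell$. Therefore $\nabla\cdot\mathbf f_\ell\ge-w_\ell\ge-p/2$, and

$$V\ge W-\tfrac12P+\tfrac12\nabla\cdot F^{en}\ge\tfrac12W-Cn+\tfrac12\nabla\cdot F^{en}.$$

After integration by parts, the last term contributes at least $-\|F^{en}\|_\infty\|\psi\|\|\nabla\psi\|\ge-\frac14\|\nabla\psi\|^2-Cn\|\psi\|^2$. This proves Eq. (12).

It remains to bound $F^{ee}$ and $\nabla P$. Fix $s\in[\ell,1]$, tile $\mathbb R^3$ by cubes of side $s$, and let $\nu_g$ count the electrons in cube $g\in\mathbb Z^3$. The interval $[1,1/\ell]$ contains an interval of length at least $1/(2s)$ on which $t\le2/s$. Two electrons in the same cube thus have $p\ge c/s$. It follows that $\sum_g\nu_g(\nu_g-1)\le CsP$, and

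$$\sum_g\nu_g^3\le n+\Big(\sum_{g:\,\nu_g\ge2}\nu_g^2\Big)^{3/2}\le n+C(sP)^{3/2}.$$

For points in cubes $g$ and $g'$, we have $e^{-r^2/2s^2}\le\omega_{g-g'}$, where $\omega$ is a summable sequence independent of $s$. The Hölder and Young inequalities give

$$Y_s^2:=\sum_i\Big(\sum_je^{-|\mathbf r_{ij}|^2/2s^2}\Big)^2\le\sum_g\nu_g(\omega*\nu)_g^2\le\|\omega\|_1^2\sum_g\nu_g^3.$$

Hence $Y_s\le C[\sqrt n+(sP)^{3/4}]$. Now use $\operatorname{erfc}u\le e^{-u^2}$ and $|\nabla e^{-t^2r^2}|\le2te^{-t^2r^2/2}$. For $P\le C\Lambda$, they give

$$|F^{ee}|\le Y_\ell\le C\sqrt\Lambda,$$

$$|\nabla P|\le C\int_1^{1/\ell}t\,Y_{1/t}\,dt+C\ell^{-2}Y_\ell\le C\big(\ell^{-2}\sqrt n+\ell^{-5/4}P^{3/4}\big)\le C\Lambda^{7/6}.\qquad\square$$

We take $C_1$ large enough that $\Lambda\ge\max(2C_0n+1,n,8)$. Then $W\ge-\Lambda$ and $E_0\ge-\Lambda$. On the set $G\le5\Lambda$, which contains the supports of $\chi$ and $\nabla\theta$, we have

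$$|W|\le5\Lambda,\qquad |x|\le\sqrt{6\Lambda}\,L<D/2,\qquad|\nabla G|\le C\Lambda^{7/6}.$$

Treating $\kappa\ge\frac12$ and $\kappa<\frac12$ separately gives $(\kappa^b)'\le\frac32b\kappa^{b-1}\le3b(\kappa^b+2^{-b})$. Moreover, $\kappa^b=2\theta/\pi\le\sigma$. Thus

$$|\nabla\theta|\le Cb\Lambda^{1/6}(\sigma+2^{-b}),$$

with $C$ independent of $C_1$. Since $b\le(\Lambda/C_1)^{1/3}$, a sufficiently large $C_1$ ensures

$$|\nabla\theta|^2\le\Lambda(\sigma^2+4^{-b}).\tag{13}$$

Inserting Lemma 4 and Eq. (13) into Eq. (7) proves Eq. (8).

### B. Capping and plane-wave projection (proof of Theorem 2)

*(a)* Let $\psi$ be a periodic antisymmetric $H^1$ function. The function $\chi$ is permutation symmetric and supported inside the cube, so $\chi\psi$ is an admissible state on $\mathbb R^d$. Expanding the gradients and using Eq. (13), we find

$$\langle\psi|\tilde H|\psi\rangle=q[\chi\psi]+\tfrac12\|\nabla(\sigma\psi)\|^2+\Lambda\|\sigma\psi\|^2-\tfrac12\big\||\nabla\theta|\psi\big\|^2\ge q[\chi\psi]-\tfrac12\Lambda4^{-b}\|\psi\|^2.$$

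Every $(k+1)$-dimensional space of such functions contains a nonzero $\psi$ with $q[\chi\psi]\ge E_k\|\chi\psi\|^2$. This is trivial if $\psi\mapsto\chi\psi$ has a kernel on that space, and follows from the min–max principle otherwise. As $E_k\le0$, we have $E_k\|\chi\psi\|^2\ge E_k\|\psi\|^2$. The min–max principle for $H_N$ now gives the claim.

*(b)* Put $\psi=\zeta\Psi$. Equation (12) gives $\|\nabla\Psi\|^2\le Cn$. Also, $|\nabla\zeta|\le C/L$ and $|\nabla^2\zeta|\le Cn/L^2$. Therefore

$$\|(H-E)\psi\|=\|\nabla\zeta\cdot\nabla\Psi+\tfrac12(\nabla^2\zeta)\Psi\|\le C\Lambda2^{-b}.\tag{14}$$

Testing the eigenvalue equation against $(\sigma\zeta)^2\Psi$ gives the Agmon identity

$$q[\sigma\psi]-E\|\sigma\psi\|^2=\tfrac12\big\||\nabla(\sigma\zeta)|\Psi\big\|^2.$$

We bound its two sides. On the support of $\sigma\zeta$, we have $W\ge4\Lambda-1$ and hence $\frac12W-C_0n\ge\Lambda$. By Eq. (12) and $E\le0$, the left side is at least $\frac14\|\nabla(\sigma\psi)\|^2+\Lambda\|\sigma\psi\|^2$.

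On the right, $\frac12|\nabla(\sigma\zeta)|^2\le\frac34\zeta^2|\nabla\theta|^2+\frac32|\nabla\zeta|^2$. By Eq. (13), the right side is at most $\frac34\Lambda\|\sigma\psi\|^2+C\Lambda4^{-b}$. Together,

$$\|\nabla(\sigma\psi)\|^2+\Lambda\|\sigma\psi\|^2\le C\Lambda4^{-b}.\tag{15}$$

Hardy's inequality, $\|u/r\|\le2\|\nabla u\|$ in $\mathbb R^3$, applied to each pair gives

$$\|Vu\|\le Cn^2\|u\|_{H^1}.\tag{16}$$

Since $(\tilde H-E)\psi=(H-E)\psi+\sigma(\Lambda-V)\sigma\psi$, Eqs. (14)–(16) imply $\|(\tilde H-E)\psi\|\le\mathrm{poly}(\Lambda)2^{-b}$.

Finally, Eqs. (14) and (16) give $\|\nabla^2\psi\|\le\mathrm{poly}(\Lambda)$. All discarded modes have momentum at least $K$, so $\|(1-\Pi)\psi\|_{H^1}\le\mathrm{poly}(\Lambda)/K$. Applying Eq. (16) to $\chi u$ shows that $\|\tilde Vu\|\le\mathrm{poly}(\Lambda)\|u\|_{H^1}$ for periodic $u$. Because $\Pi$ commutes with $T$,

$$(H_N-E)\Pi\psi=\Pi(\tilde H-E)\psi-\Pi\tilde V(1-\Pi)\psi.$$

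Both terms are at most $\mathrm{poly}(\Lambda)2^{-b}$ in norm. $\square$

### C. Evaluation of the pair sums

We use a position grid of spacing $h=2^{-\Theta(b)}$, fine enough to contain the nuclei. Note that $n$, $\Lambda$ and $D$ are all at most $2^{O(b)}$.

**Lemma 5.** *For any fixed $C'$, a reversible circuit of size $n\,\mathrm{poly}(b)$ and depth $\mathrm{poly}(b)$ computes $\tilde W$ and all components of $\tilde F$ to accuracy $2^{-C'b}$, for every grid configuration.*

*Proof.* It suffices to compute $W$, $\nabla W$ and $F$ to $O(b)$ digits. Equation (7) is a $\mathrm{poly}(\Lambda)$-Lipschitz function of these quantities and $x$. It needs only sums over $O(n)$ terms and scalar arithmetic. The constant $V_{nn}$ is computed classically.

*Reduction to Gaussians.* The kernel $w_s$ is a Gaussian, and

$$v_s=\frac2{\sqrt\pi}\int_0^{1/s}e^{-t^2r^2}dt,\qquad\mathbf f_s=\frac{\mathbf r}{\sqrt\pi}\int_{1/s}^\infty e^{-t^2r^2}dt.$$

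All distances are either zero or between $h$ and $2^{O(b)}$. We may therefore restrict these integrals, and that for $\nabla v_s$, to $2^{-O(b)}\le t\le2^{O(b)}$. Split this range into $O(b)$ intervals $[\tau,2\tau]$.

On the complex disc $|t-\frac32\tau|\le\tau$, we have $\operatorname{Re}t^2\ge0$ and so $|e^{-t^2r^2}|\le1$. Gauss quadrature on each interval thus converges geometrically in the number of nodes, uniformly in $r$ [23]. Hence $O(b)$ nodes per interval suffice. We are left with $O(b^2)$ tasks of computing, for all $i$,

$$\sum_\alpha c_\alpha\,e^{-t^2|\mathbf r_i-\mathbf y_\alpha|^2}\quad\text{and}\quad\sum_\alpha c_\alpha\,(\mathbf r_i-\mathbf y_\alpha)\,e^{-t^2|\mathbf r_i-\mathbf y_\alpha|^2}.$$

The weights $c_\alpha$ are known, and self terms are constants that can be subtracted.

*One Gaussian.* Tile space by cubes whose side $a$ is a power of two with $ta=\Theta(\sqrt b)$. For a large enough implied constant, sources outside the 27 cubes surrounding $\mathbf r_i$ are negligible. Inside them, $t^2r^2=O(b)$, so a Taylor polynomial of degree $O(b)$ approximates the exponential to the required accuracy.

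Each sum is then a combination of $O(b^3)$ moments $\sum_\alpha c_\alpha\mathbf y_\alpha^{\,\beta}$ over these 27 cubes, with coefficients polynomial in $\mathbf r_i$. Here $\beta$ is a multi-index. Arithmetic with $\mathrm{poly}(b)$ digits suffices.

*Data movement.* Each source creates 27 records containing its moments, one labeled by each surrounding cube. Each electron creates one further target record with zero moments, labeled by its own cube. We sort the $O(n)$ records by label, with sources before targets, using a sorting network with $O(n\log^2n)$ comparators and depth $O(\log^2n)$ [24].

Prefix sums within each run of equal labels take $O(\log n)$ rounds of recursive doubling. They deliver the required moments to every target, and a second sort restores the original order. The wiring does not depend on the configuration. Computing, copying the output and uncomputing makes the circuit reversible. $\square$

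### D. Block encoding of the resolvent (proof of Theorem 3)

*Vector preparation.* We store the index $0,\dots,d$ of Eq. (10), and one spare value, in unary form. Suppose the components of a unit vector are held in registers to $O(b)$ digits. A binary tree of partial sums of squares gives the angles for a binary tree of two-qubit rotations. Followed by phase gates, these rotations map $|e_0\rangle$ to the vector. This takes $n\,\mathrm{poly}(b)$ gates and depth $\mathrm{poly}(b)$, with error $2^{-C'b}$.

*The factors.* For a plane wave of momentum $k\in\mathbb R^d$, the isometry $A$ prepares the unit vector

$$\frac{(\sqrt\mu,\;ik/\sqrt2)}{\sqrt{\mu+|k|^2/2}}.$$

Projecting its index onto $e_0$ block encodes $A_0$. Next,

$$2M=\tfrac13\big(|y_0\rangle\langle e_0|+|y_1\rangle\langle e_0|+|e_0\rangle\langle y_1|\big),\qquad y_0=\frac{6\tilde W}\mu e_0,\quad y_1=-\frac{6}{\sqrt{2\mu}}\,(0,\tilde F).$$

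Both vectors have norm at most $\frac34$. To block encode $|y\rangle\langle e_0|$, we flag inputs other than $e_0$, prepare $(y,\sqrt{1-|y|^2})$, and flag the spare index value. Lemma 5 supplies the components. A uniform linear combination of the three terms block encodes $2M(x)$ at each grid point.

*Quadrature.* We pad each momentum register from $m$ to $D/h$ values and Fourier transform to the grid. We then apply $2M$, transform back, and flag momenta outside the basis.

For $\xi$ in the range of $\Pi$, let $\xi^h$ be the step function that takes the value of $\xi$ at the corner of each grid cell. Define $M^h$ in the same way. The circuit has matrix elements $2\langle\xi^h|M^h|\xi'^h\rangle$, which we compare with $2\langle\xi|M|\xi'\rangle$.

The discrete Parseval identity gives $\|\xi^h\|=\|\xi\|$. Applied to $\xi(\cdot+s)-\xi$ and averaged over $s\in[0,h)^d$, it also gives $\|\xi^h-\xi\|\le dKh\|\xi\|$.

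Let $\mathcal C$ be the set on which some electron is within $\sqrt h$ of another particle. With all other coordinates fixed, $\sup_{\mathbf r_i}|\xi|^2\le(m/D)^3\int|\xi|^2d\mathbf r_i$. Summing over pairs yields

$$\|1_{\mathcal C}\,\xi\|^2\le Cn^2(K\sqrt h)^3\|\xi\|^2.$$

On any grid cell that meets the complement of $\mathcal C$, all distances involving an electron exceed $\sqrt h/2$. There $F$ has Lipschitz constant $\mathrm{poly}(\Lambda)/\sqrt h$. The functions $W$, $\theta$ and $\nabla\theta$ have Lipschitz constant $\mathrm{poly}(\Lambda)$ on the whole cube. Hence $\|M^h(x)-M(x)\|\le\mathrm{poly}(\Lambda)\sqrt h$ outside $\mathcal C$.

Since $\|M\|,\|M^h\|\le\frac14$ everywhere, the total quadrature error is at most

$$\mathrm{poly}(\Lambda)\big[Kh+(K\sqrt h)^3+\sqrt h\big].$$

This is below $2^{-C'b}$ for a suitable $h=2^{-\Theta(b)}$.

*The series.* Placing this circuit between $A$ and $A^\dagger$ block encodes $2X$. The bracket in Eq. (11) is a convex combination of powers of $-2X$. We truncate it after $O(b)$ terms and implement it as a linear combination of products of block encodings [25].

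Errors add over the $\mathrm{poly}(b)$ factors, so a large $C'$ gives total error at most $2^{-b}$. Control signals are distributed by fan-out trees, and each rotation is synthesized with $\mathrm{poly}(b)$ gates. $\square$

### E. Energy estimation (proof of Theorem 1)

Choose $C_3$ so that $b\ge b_0+\log_2n+2$ and both error terms in Theorem 2 are at most $\gamma\varepsilon/32$. This is possible because $\Lambda\le C(n+b^3)$. By part (a), $H_N$ has no antisymmetric eigenvalue below $E_0-\varepsilon/8$.

Let $\psi_N=\Pi\zeta\Psi_0$, and let $\mathcal P$ be the spectral projector of $H_N$ onto $[E_0-\varepsilon/8,E_0+\varepsilon/8]$. Part (b) gives $\|(1-\mathcal P)\psi_N\|\le\gamma/4$. Since $\zeta=1$ on the support of $\phi$, we also have $|\langle\phi_N|\psi_N\rangle|\ge3\gamma/4$. As $\|\psi_N\|\le1$, it follows that

$$\|\mathcal P\phi_N\|\ge\gamma/2.\tag{17}$$

An energy $E$ of $H_N$ corresponds to the eigenvalue $\lambda(E)=\mu/[2(E+\mu)]$ of $B$. This function is decreasing. On $[-\Lambda,1]$ it takes values in $[\frac13,\frac23]$ and satisfies $|\lambda'|\ge c/\mu$.

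We use three results of Ref. [25].

1. A symmetric step function can be approximated to accuracy $\delta$, outside transition regions of width $\Delta$, by an even polynomial of degree $O(\Delta^{-1}\log(1/\delta))$ that is bounded by 1 on $[-1,1]$.
2. Any real even polynomial of degree $j$ with this bound can be applied to the singular values of a block-encoded operator, using $O(j)$ calls to the encoding and its inverse.
3. An error $\delta'$ in the encoded operator changes the result by at most $4j\sqrt{\delta'}$.

For a test energy $E^*\in[-\Lambda,0]$, we thus obtain a polynomial $f$ of degree $j=O\big((\mu/\varepsilon)\log(2/\gamma)\big)$ with

$$f\ge\tfrac34\ \text{ on }[\lambda(E^*),1],\qquad |f|\le\gamma/100\ \text{ on }[0,\lambda(E^*+\varepsilon/8)].$$

The exact operator $B$ preserves antisymmetry. Equation (17) and the lower bound on the spectrum therefore give

$$\|f(B)\phi_N\|\ge\frac{3\gamma}8\ \text{ if }E^*\ge E_0+\frac\varepsilon8,\qquad\|f(B)\phi_N\|\le\frac\gamma{100}\ \text{ if }E^*\le E_0-\frac\varepsilon4.$$

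Using the circuit of Theorem 3 in place of $B$ changes these norms by at most $4j2^{-b/2}$, which is below $\gamma/100$ for large $C_3$. This bound includes any leakage out of the antisymmetric subspace.

Amplitude estimation [26] distinguishes the two cases with $O(1/\gamma)$ uses of the filter and of $U_\phi$. Following Ref. [21], we bisect $[-\Lambda,0]$ with this test. The endpoints always satisfy $E_-\le E_0+\varepsilon/8$ and $E_+\ge E_0-\varepsilon/4$. After $O(b)$ steps, $E_+-E_-\le\varepsilon/2$, and the midpoint lies within $\varepsilon$ of $E_0$.

Majority votes over $O(\log b)$ repetitions of each test give overall success probability at least $2/3$. In total, $B$ is used $\tilde O(\mu/(\gamma\varepsilon))=\tilde O(n/(\gamma\varepsilon))$ times. Theorem 3 then gives the stated gate count, depth and number of qubits. $\square$
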